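\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\C}{{\bf C}}
\newcommand{\T}{{\bf T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sll}{\mathfrak{sl}_2}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\begin{document}

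\title{Eisenstein congruences for closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue, for closed orientable $3$-manifolds, of the Herbrand--Ribet criterion for Eisenstein congruences. Provided that the relevant abelian covers are rational homology spheres, a diagonal mod $p$ representation $\diag(\chi,1)$ of the fundamental group lifts to an irreducible representation over a local field if and only if $\dim H^1(M;\chi) > \dim H^0(M;\chi)$. There is no restriction on multiplicities, and $\chi$ may be trivial. It follows that, for $p$ odd, every infinite pro-$p$ completion of such a group has an infinite quotient that is linear over a local field. This is the opposite of what the Fontaine--Mazur conjecture predicts for class field towers. For nontrivial $\chi$ we construct a ring which plays the part of the cuspidal Hecke algebra, and we compute its Eisenstein quotient and its Eisenstein ideal modulo the square in terms of the homology of an abelian cover.
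\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, orientable $3$-manifold with fundamental group $\pi$, and let $p$ be a prime. This paper concerns congruences modulo $p$ between abelian and irreducible representations of $\pi$ in $\PGL_2$. Fix a finite field $k$ of characteristic $p$ and a character $\chi \colon \pi \to k^{\times}$, and set
$$
  \bar{\rho}_{\chi} = \begin{pmatrix} \chi & 0 \\ 0 & 1 \end{pmatrix}
  \colon \pi \to \PGL_2(k).
$$
A {\em lift} of $\bar{\rho}_{\chi}$ is a homomorphism $\pi \to \PGL_2(\OO_E)$ reducing to $\bar{\rho}_{\chi}$, where $E$ is a nonarchimedean local field, of either characteristic, whose residue field contains $k$. A lift is {\em irreducible} if it fixes no point of ${\bf P}^1(\bar{E})$.

\begin{question} \label{question}
When does $\bar{\rho}_{\chi}$ have an irreducible lift?
\end{question}

For the Galois group of $\Q$, lifts of this kind are supplied by cusp forms congruent to Eisenstein series. K.\ Ribet \cite{ribet} used them to construct unramified extensions of $\Q(\mu_p)$, and B.\ Mazur and A.\ Wiles \cite{mw} related the depth of the congruence to the size of an eigenspace of the class group. In the dictionary of arithmetic topology \cite{morishita, reznikov}, this eigenspace corresponds to the homology of $M$ twisted by $\chi$. Ribet's passage from a lift to a homology class works for any group. The difficulty lies in the other direction, since a $3$-manifold comes with no modular forms from which to build the lift. We do not know of Question \ref{question} having been posed in print for closed manifolds. We answer it under the following assumption, which corresponds to the finiteness of class groups.

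\begin{hypothesis} \label{hyp}
The group $H_1(M;\Z)$ is finite, and $H^1(M;\psi) = 0$ for every character $\psi \colon \pi \to \overline{\Q}_p^{\times}$ that reduces to $\chi$.
\end{hypothesis}

This holds for all $p$ and $\chi$ if the maximal abelian cover of $M$ is a rational homology sphere. An example in Section \ref{prop} shows that it cannot be omitted. We call $M$ {\em non-Haken} if it is irreducible and contains no two-sided incompressible surface.

\begin{theorem} \label{main}
Assume Hypothesis \ref{hyp}. Then $\bar{\rho}_{\chi}$ has an irreducible lift if and only if
$$
  \dim_k H^1(M;\chi) > \dim_k H^0(M;\chi).
$$
If $M$ is non-Haken, then every irreducible lift is defined over a finite extension of $\Q_p$.
\end{theorem}

The case $\chi = 1$ bears on the pro-$p$ completion of $\pi$, which is the counterpart of the Galois group of a $p$-class field tower. The conjecture of J.-M.\ Fontaine and Mazur \cite{fm}, as extended by N.\ Boston \cite{boston}, asserts that such a Galois group has finite image in every continuous representation over a local field. Particular $3$-manifolds are known to behave differently (see, e.g., \cite{cd, be}). We find that all of them do, unless the tower is finite.

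\begin{corollary} \label{fmcor}
Let $p$ be odd, let $M$ be any closed orientable $3$-manifold, and let $P$ be the pro-$p$ completion of $\pi$. At least one of the following holds:
\begin{enumerate}
  \item[a.] $P$ is a finite cyclic group,
  \item[b.] some cyclic cover of $M$ of $p$-power degree has positive first Betti number,
  \item[c.] $P$ has a continuous representation in $\PGL_2$ of a local field with Zariski dense image.
\end{enumerate}
In particular, if $P$ is infinite, then it has an infinite quotient that is linear over a local field. If $M$ is non-Haken, this quotient may be taken to be $p$-adic analytic.
\end{corollary}

For $\chi \neq 1$, we also measure the congruence. Let $\OO$ be the ring of Witt vectors of $k$, and let $\Lambda = \OO[H_1(M;\Z_p)]$. Let $M'$ be the abelian cover of $M$ with group $G = \chi(\pi) \times H_1(M;\Z_p)$. Write $H^{(\chi^{\pm 1})}$ for the summand of $H_1(M';\OO)$ on which $\chi(\pi)$ acts by the Teichm\"uller lift of $\chi^{\pm 1}$. The Fitting ideal of $H^{(\chi)}$ over $\Lambda$ has a generator $\tau$. We show in Theorem \ref{eisthm} that the ring of invariant functions on the space of lifts is a fiber product $\Lambda \times_{\Lambda/(\tau)} \T$. The ring $\T$ accounts for the irreducible lifts, and it has an ideal $\I$ with
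$$
  \T/\I \cong \Lambda/(\tau), \qquad
  \I/\I^2 \cong (H^{(\chi)} \otimes_{\OO} H^{(\chi^{-1})})_G.
$$
If $M$ is non-Haken, then $\T$ is finite and flat over $\OO$, as a cuspidal Hecke algebra would be. The first isomorphism parallels the results of Mazur--Wiles and M.\ Ohta \cite{ohta}. The second parallels R.\ Sharifi's description of the Eisenstein ideal modulo its square through products of off-diagonal matrix entries \cite[Section 3]{sharifi}, in which one of the two factors is cyclic.

The closest topological results concern knot groups in characteristic zero, where the variable of the Alexander polynomial plays the part that $p$ plays here. G.\ Burde \cite{burde} and G.\ de Rham \cite{derham} attached nonabelian reducible representations to the roots of that polynomial. These were deformed to irreducible representations, for simple roots, by C.\ Frohman and E.\ Klassen \cite{fk} and by M.\ Heusener, J.\ Porti, and E.\ Su\'arez Peir\'o \cite{hps}. Y.\ Liu \cite{liu} treats roots of odd order on the unit circle, and \cite{heusener} is a survey. As for closed manifolds, an irreducible mod $p$ representation (with $p$ odd) always has a nonconstant lift. This follows from Mazur's dimension bound \cite{mazur}, as Poincar\'e duality gives as many parameters as obstructions.

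That count does not settle the reducible case. If one deforms a nonsplit extension, the projective space of nonsplit extensions may account for the whole of the predicted dimension. Our method works instead at the split point, with invariant functions. The $3$-cell of $M$ yields a linear relation among the equations defining a lift, and we put this relation in an exact normal form. We then allow the equations to vary subject to the relation. The irreducible solutions of the varying equations form an irreducible scheme of known dimension, and the condition on $H^1$ places $\bar{\rho}_{\chi}$ in its closure. Cutting back down to the original equations leaves a curve through $\bar{\rho}_{\chi}$, and Hypothesis \ref{hyp} prevents this curve from being reducible. The dimension count resembles the generalized principal ideal theorem of Eisenbud--Evans and Bruns \cite{bruns}, and the variation of the equations is an algebraic version of the perturbations of gauge theory \cite{taubes}.

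Sections \ref{defring} and \ref{eis} treat $\chi \neq 1$, and Section \ref{trivial} treats $\chi = 1$. Corollary \ref{fmcor} is proven in Section \ref{prop}.

\section{Preliminaries} \label{prelim}

The manifold $M$ is obtained by integral surgery on the closure of a pure braid. The braid acts on a free group by conjugating each generator, and it fixes the product of the generators. This gives the following presentation \cite{ga} (see also \cite{winkel}), which we fix throughout.

\begin{theorem}[Gonz\'alez-Acu\~na]
There is a presentation $\pi = \langle x_1, \ldots, x_n \mid r_1, \ldots, r_n \rangle$ such that, in the free group on the $x_i$,
\begin{equation} \label{artin}
  (r_1^{-1}x_1r_1)(r_2^{-1}x_2r_2) \cdots (r_n^{-1}x_nr_n) = x_1x_2 \cdots x_n.
\end{equation}
\end{theorem}

We write $r = \dim_k H^1(M;\chi)$. Two standard facts will be used without comment. First, the normalization of a one-dimensional complete noetherian local domain with finite residue field is the ring of integers of a local field. Second, a representation over $\OO_E$ with upper triangular reduction acquires diagonal reduction on conjugating by $\diag(\varpi^{1/2},1)$, where $\varpi$ is a uniformizer.

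\begin{lemma} \label{regular}
Let $I$ be an ideal of a ring $A$. Let $g = (g_1, \ldots, g_l)$ be a sequence in $A$ whose image in $A/I$ is regular. Then $I \cap (g) = I \cdot (g)$.
\end{lemma}

\begin{proof}
If $\sum a_ig_i \in I$, then $(a_i)$ is congruent modulo $I$ to a combination of Koszul relations. Subtracting this combination does not change the sum and puts each $a_i$ in $I$.
\end{proof}

The next lemma proves the last sentence of Theorem \ref{main}. The argument is that of M.\ Culler and P.\ Shalen \cite{cs}.

\begin{lemma} \label{charzero}
If $M$ is non-Haken, then $\bar{\rho}_{\chi}$ has no irreducible lift over a field of characteristic $p$.
\end{lemma}

\begin{proof}
Let $\rho$ be such a lift. Choose matrices over $\OO_E$ that represent the $\rho(x_i)$ and have diagonal reduction, and let $\Gamma$ be the group they generate. Suppose that $\tr(g)^2/\det(g)$ is transcendental over $\F_p$ for some $g \in \Gamma$. It then has a pole at some discrete valuation of the finitely generated field containing the matrix entries. The element $g$ acts on the associated Bruhat--Tits tree without a fixed point. Thus $\pi$ splits nontrivially, and $M$ contains an essential sphere or a two-sided incompressible surface \cite[Section 2]{cs}, contrary to assumption.

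It follows that each element of $[\Gamma,\Gamma]$ has algebraic trace. The trace reduces to $2$, so it equals $2$, and the element is unipotent. If $[\Gamma,\Gamma]$ is nontrivial, it fixes a unique line, which $\Gamma$ preserves. Otherwise, $\Gamma$ is abelian and again preserves a line. Both conclusions contradict irreducibility.
\end{proof}

Let $N \ge 1$, and let ${\bf X}$ and ${\bf Y}$ be $N \times N$ matrices of indeterminates. Let $\ZZ$ be the quotient of $\OO[{\bf X},{\bf Y}]$ by $\det {\bf Y}$, the $2 \times 2$ minors of ${\bf X}$, and the entries of ${\bf XY}$ and ${\bf YX}$. We need a special case of a theorem of E.\ Strickland \cite{strickland} on varieties of circular complexes (see also \cite{mt}). It is used only for the flatness of $\T$, and not for Theorem \ref{main}.

\begin{theorem}[Strickland] \label{strick}
The ring $\ZZ/p\ZZ$ is a Cohen--Macaulay domain.
\end{theorem}

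\begin{lemma} \label{model}
The scheme ${\rm Spec}\, \ZZ$ is irreducible of relative dimension $N^2$ over $\OO$. It is flat over $\OO$.
\end{lemma}

\begin{proof}
Consider quadruples $(L,W,X,Y)$, where $L$ is a line and $W$ a hyperplane in $N$-space, $X$ kills $W$ and has image in $L$, and $Y$ kills $L$ and has image in $W$. They form a vector bundle over ${\bf P}^{N-1} \times {\bf P}^{N-1}$, whose total space has relative dimension $2(N-1) + 1 + (N-1)^2 = N^2$. It surjects onto ${\rm Spec}\, \ZZ$. Indeed, a nonzero $X$ determines $L$ and $W$, while for $X = 0$ they exist because $\det Y = 0$. The map is injective where $X \neq 0$, and the first statement follows.

The ideal $\mathfrak{t}$ of $p$-power torsion in $\ZZ$ is therefore nilpotent. By Theorem \ref{strick}, it lies in $p\ZZ$. Hence $\mathfrak{t} = p\mathfrak{t}$, so $\mathfrak{t} = 0$.
\end{proof}

\section{The deformation ring} \label{defring}

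In this section and the next, we suppose that $\chi \neq 1$ and that Hypothesis \ref{hyp} holds. We show here that the off-diagonal equations for a lift are governed by a single square matrix.

Fix $m$ with $\chi(x_m) \neq 1$, and set $N = n-1$. Let $R$ be the power series ring over $\OO$ in variables $u_i$ for $1 \le i \le n$ and $b_j$, $c_j$ for $j \neq m$, with maximal ideal $\m$. Put $b_m = c_m = 0$. Let $t_i$ be the product of $1+u_i$ and the Teichm\"uller lift of $\chi(x_i)$, and set
$$
  y_i = \begin{pmatrix} t_i & b_i \\ c_i & 1 \end{pmatrix}.
$$
We view $b = (b_j)_{j \neq m}$ and $c = (c_j)_{j \neq m}$ as column vectors.

Give $u_i$, $b_j$, and $c_j$ the weights $0$, $1$, and $-1$. Let $R_w$ consist of the series all of whose monomials have weight $w$. Then $S = R_0$ is the quotient of the power series ring in the $u_i$ and the entries of $X = bc^T$ by the $2 \times 2$ minors of $X$. We have $R_1 = \sum Sb_j$ and $R_{-1} = \sum Sc_j$. Let $\m_S$ be the maximal ideal of $S$, and let $I$ be the ideal generated by the entries of $X$. Every word in the $y_i^{\pm 1}$ lies in the ring
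$\left(\begin{smallmatrix} S & R_1 \\ R_{-1} & S \end{smallmatrix}\right)$,
a generalized matrix algebra in the sense of \cite{bc}.

Divide $r_i(y)$ by its lower right entry, and write the result as $1+\varphi_i$, with
$$
  \varphi_i = \begin{pmatrix} f_i^0 & f_i^+ \\ f_i^- & 0 \end{pmatrix}.
$$
Let $J \subseteq \m$ be the ideal generated by the entries of all the $\varphi_i$. The local $\OO$-algebra homomorphisms $R/J \to \OO_E$ correspond to the lifts $\rho$ for which $\rho(x_m)$ is diagonal. Every lift is conjugate to one of these. We have
$$
  S/(I,f^0) = \OO[[u_1,\ldots,u_n]]/(r_1(t)-1, \ldots, r_n(t)-1) = \Lambda.
$$
As $\Lambda$ has dimension $1$, the sequence $f^0 = (f_1^0,\ldots,f_n^0)$ is regular modulo $I$.

\begin{proposition} \label{normalform}
There is an $N \times N$ matrix $Y$ over $S$ such that $J$ is generated by $f^0$ and the entries of $Yb$ and $Y^Tc$.
\end{proposition}

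\begin{proof}
We first linearize \eqref{artin}. Set $z_i = y_i\varphi_iy_i^{-1} - \varphi_i$, and for $j < i$ set $w_{j,i} = y_{j+1} \cdots y_{i-1}$. Then $r_i(y)^{-1}y_ir_i(y) \equiv (1+z_i)y_i$ modulo $J^2$, so \eqref{artin} gives
$$
  \sum_i w_{0,i}z_iw_{0,i}^{-1} \equiv 0 \pmod{J^2}.
$$
Define
$$
  F_j = \Bigl( \varphi_j + \sum_{i > j} w_{j,i}z_iw_{j,i}^{-1} \Bigr) y_j^{-1}.
$$
The sum $\sum_j (y_jF_j - F_jy_j)$ telescopes to the preceding one. Thus
\begin{equation} \label{comm}
  \sum_j (y_jF_j - F_jy_j) \equiv 0 \pmod{J^2}.
\end{equation}

Let $F_j^+$ and $F_j^-$ be the upper right and lower left entries of $F_j$. Modulo $\m J$, the $F_j^{\pm}$ are obtained from the $f_j^{\pm}$ by invertible triangular matrices. The off-diagonal entries of \eqref{comm} show that $\sum_j (t_j-1)F_j^{\pm} \in \m J$, and $t_m-1$ is a unit. By Nakayama's Lemma, $J$ is generated by $f^0$ and the vectors $F^{\pm} = (F_j^{\pm})_{j \neq m}$.

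The upper left entry of \eqref{comm} shows that $b^TF^- - c^TF^+ \in J^2$. Express this element in products of pairs of our generators and take the part of weight $0$. We obtain
\begin{equation} \label{quadratic}
  b^TF^- - c^TF^+ = (F^-)^TKF^+ + c^TK_+F^+ - b^TK_-F^- + h,
\end{equation}
where $K$ is a matrix over $S$, the $K_{\pm}$ are matrices over $I$, and $h \in \m_S \cdot (f^0)$. For instance, a product $F_i^+F_j^+$ occurs with a coefficient in $R_{-2} = \sum_l c_lR_{-1}$, and $R_{-1}F_i^+ \subseteq I$. Such terms make up $K_+$.

Write $F^+ = Ab$ and $F^- = D^Tc$ with $A$ and $D$ over $S$. The entries of $X$ are linearly independent in $\m_S/\m_S^2$, so \eqref{quadratic} yields $D - A \equiv DKA$ modulo $\m_S$. Consequently,
$$
  (1+DK)(1-AK) = 1 + (D-A-DKA)K \equiv 1 \pmod{\m_S}.
$$
We may therefore replace $F^+$ by $(1+DK+K_+)F^+$ and $F^-$ by $(1+K_-)F^-$, and still have generators of $J$. Now $b^TF^- - c^TF^+ = h$. The left side lies in $I$, so Lemma \ref{regular} gives $h = c^TK'b$ for a matrix $K'$ over $(f^0)$. Adding $K'b$ to $F^+$, we arrive at generators with
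$$
  b^TF^- = c^TF^+.
$$

Write $F^+ = Ab$ and $F^- = D^Tc$ for these new generators, so that $c^T(A-D)b = 0$. Since $c$ is a regular sequence in $R$, we have $(A-D)b = \Omega c$ for an alternating matrix $\Omega$, which we may take to have entries in $R_2$. Write $\Omega = \sum_j b_j\Omega_j$ with each $\Omega_j$ alternating over $R_1$. Let $D'$ be the matrix over $S$ whose $j$th column is $\Omega_jc$. Then $D'b = (A-D)b$ and $c^TD' = 0$. The matrix $Y = D + D'$ satisfies $Yb = F^+$ and $Y^Tc = F^-$.
\end{proof}

Let $Y_0$ be the image of $Y$ over $\Lambda$, and set $\tau = \det Y_0$. Let $B$ be the $\Lambda$-module with generators $b_j$ and relations $Y_0b = 0$. Let $C$ be the one with generators $c_j$ and relations $Y_0^Tc = 0$.

\begin{lemma} \label{alexander}
We have $B \cong H^{(\chi)}$ and $C \cong H^{(\chi^{-1})}$, where the group elements of $\Lambda$ act on the latter through their inverses. Both $B$ and $C$ are minimally generated by $r$ elements. The element $\tau$ is not a zero divisor, and $\Lambda/(\tau)$ is finite, of the same order as $H^{(\chi)}$.
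\end{lemma}

\begin{proof}
The image of $J$ in $R/(c,f^0) = \Lambda[[b]]$ is generated by the linear forms $f_i^+$, and also by the entries of $Y_0b$. These two sets of forms thus have the same $\Lambda$-span. Let $t \colon \pi \to \Lambda^{\times}$ send $x_i$ to $t_i$. For a $\Lambda$-module $V$, it follows that $\Hom_{\Lambda}(B,V)$ is the group of cocycles $\pi \to V(t)$ that vanish at $x_m$. Since $t_m - 1$ is a unit, this is $H^1(\pi,V(t))$. As $\chi$ is nontrivial of order prime to $p$, the group $G$ has no cohomology in $V(t)$. Inflation and restriction now give
$$
  \Hom_{\Lambda}(B,V) \cong H^1(\pi,V(t)) \cong \Hom_{\Lambda}(H^{(\chi)},V),
$$
naturally in $V$. This identifies $B$, and $C$ is treated in the same way.

Taking $V = k$ shows that $Y$ has corank $r$ modulo $\m_S$. Taking $V = \overline{\Q}_p$ and using Hypothesis \ref{hyp} shows that $\tau$ is a unit in $\Lambda[1/p]$. Finally, $Y_0$ acting on $\Lambda^N$ and $\tau$ acting on $\Lambda$ have the same determinant over $\OO$, which gives the equality of orders.
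\end{proof}

If $r = 0$, then $Y$ is invertible, so $b$ and $c$ vanish in $R/J$ and every lift is reducible. This is one direction of Theorem \ref{main} for $\chi \neq 1$.

\section{The Eisenstein ideal} \label{eis}

We now suppose that $r \ge 1$. The ring of functions on the space of lifts that are invariant under diagonal conjugation is $\mathcal{T} = S/(J \cap S)$. By Proposition \ref{normalform}, the ideal $J \cap S$ is generated by $f^0$ and the entries of $YX$ and $XY$. We define
$$
  \T = \mathcal{T}/(\det Y), \qquad \I = I\T.
$$

\begin{theorem} \label{eisthm}
Suppose that $\chi \neq 1$, that Hypothesis \ref{hyp} holds, and that $r \ge 1$.
\begin{enumerate}
  \item[a.] We have $\T/\I \cong \Lambda/(\tau)$ and $\mathcal{T} \cong \Lambda \times_{\Lambda/(\tau)} \T$.
  \item[b.] Multiplication induces an isomorphism
  $$
    (H^{(\chi)} \otimes_{\OO} H^{(\chi^{-1})})_G \cong B \otimes_{\Lambda} C
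    \xrightarrow{\sim} \I/\I^2.
  $$
  \item[c.] The ring $\T$ has dimension at least $1$. Each prime $\mathfrak{p}$ with $\dim \T/\mathfrak{p} = 1$ gives an irreducible lift of $\bar{\rho}_{\chi}$ over a finite extension of the fraction field of $\T/\mathfrak{p}$.
  \item[d.] If $M$ is non-Haken, then $\T$ is free over $\OO$ of finite rank at least $r^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\mathcal{T}/I\mathcal{T} = \Lambda$, we have $\T/\I = \Lambda/(\tau)$. The relation $YX = 0$ implies that $\det Y$ kills $I\mathcal{T}$. As $\tau$ is not a zero divisor, Lemma \ref{regular} gives $I\mathcal{T} \cap (\det Y) = 0$. This proves part a, and it shows that $I\mathcal{T}$ maps isomorphically to $\I$.

By Lemma \ref{regular} again, the kernel of $I \to I\mathcal{T}$ is generated by $I \cdot (f^0)$ and the entries of $YX$ and $XY$. The module $I/I^2$ is free over $S/I$ on the products $b_ic_j$. Hence $\I/\I^2$ is the $\Lambda$-module with generators $b_ic_j$ and relations $(Y_0b)_ic_j = 0$ and $b_i(Y_0^Tc)_j = 0$. This is $B \otimes_{\Lambda} C$, and Lemma \ref{alexander} gives part b.

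For part c, note that $Y$ is singular modulo $\m_S$, since $r \ge 1$. Thus the conditions $u = 0$, ${\bf X} = 0$, and ${\bf Y} = Y \bmod \m_S$ define a $k$-point of $\ZZ[u_1,\ldots,u_n]$. Let $\widehat{\ZZ}$ be the completed local ring at this point. It has dimension $N^2+n+1$ by Lemma \ref{model}, and it is an $S$-algebra via $X \mapsto {\bf X}$. By construction,
\begin{equation} \label{section}
  \T = \widehat{\ZZ}/({\bf Y} - Y,\ f^0).
\end{equation}
There are $N^2+n$ equations in \eqref{section}, so $\dim \T \ge 1$.

Let $\mathfrak{p}$ be as in part c, and let $\OO_E$ be the normalization of $\T/\mathfrak{p}$. Since $\T/\I$ is finite, the image of $X$ over $\OO_E$ is nonzero. It has rank one, and its entries lie in the maximal ideal. After a ramified quadratic extension of $E$, it factors as $\beta\gamma^T$ for nonzero vectors $\beta$ and $\gamma$ with entries in the maximal ideal. Extend $S \to \OO_E$ to $R$ by $b \mapsto \beta$ and $c \mapsto \gamma$. The equations $YX = XY = 0$ force $Y\beta = Y^T\gamma = 0$. So $J$ maps to zero, and we obtain a lift. The only fixed points of $y_m$ are the two coordinate lines. Neither is fixed by all the $y_j$, because $\beta$ and $\gamma$ are nonzero. The lift is therefore irreducible.

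Now let $M$ be non-Haken. By part c and Lemma \ref{charzero}, the ring $\T/p\T$ has dimension $0$. Hence $\T$ is finite over $\OO$, and the equations in \eqref{section} form a system of parameters in $\widehat{\ZZ}/p\widehat{\ZZ}$. They are a regular sequence there by Theorem \ref{strick}. Since $\widehat{\ZZ}$ is flat over $\OO$, so is $\T$ \cite[Corollary to Theorem 22.5]{matsumura}. The ideal $\I$ has finite index in $\T$, so it is free over $\OO$ of the same rank. It needs $r^2$ generators even as a $\T$-module, by part b.
\end{proof}

Part c completes the proof of Theorem \ref{main} for $\chi \neq 1$.

\begin{example}
Suppose that $H^{(\chi)} \cong k$. Then $\I$ is the maximal ideal of $\T$, and it is principal by part b. So $\T$ is a discrete valuation ring. For instance, let $p$ be odd, let $M$ be the prism manifold with group $\Z/p\Z \rtimes \Z/4\Z$, and let $\chi$ be the quadratic character with values in $k = \F_p$. Then $M'$ is a lens space and $H^{(\chi)} \cong \F_p$. The irreducible lifts have dihedral image of order $2p$, and $\T = \Z_p[\zeta_p+\zeta_p^{-1}]$.
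\end{example}

\section{The trivial character} \label{trivial}

In this section $\chi = 1$. Every lift has image in a pro-$p$ group. If $r \le 1$, the closure of the image is procyclic and the lift is reducible. So we assume that $r \ge 2$ and that Hypothesis \ref{hyp} holds, and we construct an irreducible lift.

If $p = 2$, then $\pi$ surjects onto the Klein four-group generated by
$\left(\begin{smallmatrix} 1 & 0 \\ 0 & -1 \end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix} 0 & 1 \\ 1 & 0 \end{smallmatrix}\right)$
in $\PGL_2(\Z_2)$. This group is irreducible with unipotent reduction, so a conjugate is a lift. From now on, $p$ is odd.

For traceless matrices $v$ and $w$, put $(v,w) = \frac{1}{2}\tr(vw)$ and $v \times w = \frac{1}{2}(vw-wv)$. The form $(u, v \times w)$ is alternating, and
\begin{equation} \label{cross}
  vw = (v,w) + v \times w, \qquad u \times (v \times w) = (u,v)w - (u,w)v.
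\end{equation}

We now let $R$ be the power series ring over $\OO$ in the entries of $n$ generic traceless matrices $v_1, \ldots, v_n$. Let $S$ be the closed $\OO$-subalgebra generated by the invariants $(v_i,v_j)$ and $(v_i,v_j \times v_l)$. It is the completion of a finitely generated graded domain over $\OO$ at its homogeneous maximal ideal. The fraction field of that domain is generated by the $3n-3$ algebraically independent invariants
$$
  (v_1,v_1),\ (v_1,v_2),\ (v_2,v_2), \quad \text{and} \quad
  (v_1,v_j),\ (v_2,v_j),\ (v_1 \times v_2,v_j) \ \text{ for } j \ge 3.
$$
Thus $S$ is a complete noetherian local domain of dimension $3n-2$.

Let $\LL$ be the $S$-span of the $v_i$ and the $v_i \times v_j$. By \eqref{cross}, it is closed under $\times$ and satisfies $(\LL,\LL) \subseteq S$. So $S \oplus \LL$ is an algebra, which contains the matrices $y_i = 1+v_i$ and their inverses. Let $f_i \in \LL$ be the traceless part of $r_i(y)$. The lifts of $\bar{\rho}_1$ are the zeros of $f = (f_1,\ldots,f_n)$.

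\begin{lemma} \label{moment}
There is an $R$-linear endomorphism $U$ of $\sll(R)^n$ that restricts to an automorphism of $\LL^n$ and for which $F = Uf$ satisfies
\begin{equation} \label{momenteq}
  \sum_j v_j \times F_j = 0.
\end{equation}
\end{lemma}

\begin{proof}
We have $r_i(y)^{-1}y_ir_i(y) - y_i = 2r_i(y)^{-1}(v_i \times f_i)$. Telescoping the difference of the two sides of \eqref{artin} gives
\begin{equation} \label{telescope}
  \sum_i P_i\,(v_i \times f_i)\,Q_i = 0,
\end{equation}
where $P_i$ and $Q_i$ are words in the $y_j^{\pm 1}$. Write $P_i = \alpha + a$ and $Q_i = \alpha' + a'$, with $\alpha, \alpha' \in S^{\times}$ and $a, a' \in \LL$. By \eqref{cross}, for traceless $w$ the traceless part of $P_iwQ_i$ is
$$
  \lambda_i w + a \times (\alpha'w - a' \times w) - a' \times (\alpha w + a \times w),
$$
where $\lambda_i = \alpha\alpha' + (a,a') \in S^{\times}$. The Jacobi identity reads
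$$
  (v_j \times v_l) \times z = v_j \times (v_l \times z) - v_l \times (v_j \times z).
$$
It allows us to rewrite the last two terms as $\sum_j v_j \times U_{ji}(w)$, for $R$-linear maps $U_{ji}$ that preserve $\LL$. Define
$$
  (Uz)_j = \lambda_jz_j + \sum_i U_{ji}(v_i \times z_i).
$$
Then the traceless part of \eqref{telescope} is \eqref{momenteq}. The second term in the definition of $U$ vanishes modulo the maximal ideal of $R$. Since $\LL$ is compact, a geometric series inverts $U$ on $\LL^n$.
\end{proof}

The next lemma writes the $3n$ equations $f = 0$ in terms of $3n-3$ fractions that tend to zero along an arc. It is here that we use the assumption $r \ge 2$.

\begin{lemma} \label{arc}
There exist $\delta \in S$, elements $s_1, \ldots, s_{3n-3} \in S[1/\delta]$, elements $\mu_1, \ldots, \mu_{3n-3} \in \LL^n$, and a local $\OO$-algebra homomorphism $\theta \colon R \to k[[\epsilon]]$ such that
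$$
  f = \sum_l s_l\mu_l, \qquad \theta(\delta) \neq 0, \qquad
  \theta(s_l) \in \epsilon k[[\epsilon]] \ \text{ for all } l.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{moment}, it suffices to write $F$ in this form. The linear part of $f$ is given by the matrix of exponent sums of the relators. Its kernel over $k$ is $\Hom(\pi,k) \subseteq k^n$. For $g \in {\rm GL}_n(\OO)$, replacing the columns $(v_j)$ and $(F_j)$ by $g(v_j)$ and $(g^T)^{-1}(F_j)$ preserves $S$, $\LL$, and \eqref{momenteq}. We may thus assume that the kernel is spanned by the first $r$ standard basis vectors. Fix $e_1, e_2 \in \sll(k)$ such that $e_1$, $e_2$, and $e_3 = e_1 \times e_2$ form a basis.

Suppose first that $r \ge 3$, and set $\delta = (v_1, v_2 \times v_3)$. Each element of $\LL$ is uniquely an $S[1/\delta]$-linear combination of $v_1$, $v_2$, and $v_3$. Define $\sigma_{ij}$ for $i \le 3$, first for $j > 3$ and then for $j \le 3$, by
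$$
  F_j = \sum_{i=1}^3 \sigma_{ij}v_i \quad (j > 3), \qquad
  F_i = \sum_{j=1}^n \sigma_{ij}v_j \quad (i \le 3).
$$
In \eqref{momenteq} the terms with $j > 3$ cancel, leaving $\sum_{i,j \le 3} \sigma_{ij}\, v_i \times v_j = 0$. Hence $\sigma_{ij} = \sigma_{ji}$ for $i, j \le 3$. We have written $F$ as a combination of elements of $\LL^n$ with $3(n-3)+6 = 3n-3$ coefficients. Let $\theta$ send $v_i$ to $\epsilon e_i$ for $i \le 3$ and to $0$ for $i > 3$. It kills the linear part of $f$, so $\theta(F) \equiv 0 \bmod \epsilon^2$. Therefore $\epsilon$ divides every $\theta(\sigma_{ij})$.

Now suppose that $r = 2$, and set $\delta = (v_1 \times v_2, v_1 \times v_2)$. We use the basis $v_1$, $v_2$, $v_1 \times v_2$. For $j \ge 3$, write
$$
  F_j = \sigma_{1j}v_1 + \sigma_{2j}v_2 + \nu_j\, v_1 \times v_2,
$$
and put
$$
  F_1' = F_1 - \sum_{j \ge 3} (\sigma_{1j}v_j + \nu_j\, v_2 \times v_j), \qquad
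  F_2' = F_2 - \sum_{j \ge 3} (\sigma_{2j}v_j + \nu_j\, v_j \times v_1).
$$
By \eqref{momenteq} and the Jacobi identity, $v_1 \times F_1' + v_2 \times F_2' = 0$. Pairing with $v_2$ and with $v_1$ shows that $F_1'$ and $F_2'$ are orthogonal to $v_1 \times v_2$. So $F_i' = \sigma_{i1}v_1 + \sigma_{i2}v_2$, and the same relation gives $\sigma_{12} = \sigma_{21}$. There are $3(n-2)+3 = 3n-3$ coefficients.

To define $\theta$ in this case, note that the triple cup product on $H^1(M;k)$ is an alternating trilinear form on a plane, hence zero. By Poincar\'e duality, all cup products of classes in $H^1(M;k)$ vanish. They vanish in $H^2(\pi;k)$ as well, since this group injects into $H^2(M;k)$. The assignment $v_1 \mapsto \epsilon e_1$, $v_2 \mapsto \epsilon e_2$, and $v_j \mapsto 0$ for $j \ge 3$ is a representation of $\pi$ over $k[\epsilon]/(\epsilon^2)$. The obstruction to extending it over $k[\epsilon]/(\epsilon^3)$ is a combination of such cup products, so an extension exists. Let $\theta$ be any homomorphism to $k[[\epsilon]]$ that reduces to this extension.

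Then $\theta(F) \equiv 0 \bmod \epsilon^3$, and $\theta(v_j) \equiv 0 \bmod \epsilon^2$ for $j \ge 3$. The matrices $\epsilon^{-1}\theta(v_1)$, $\epsilon^{-1}\theta(v_2)$, and $\epsilon^{-2}\theta(v_1 \times v_2)$ form a basis of $\sll(k[[\epsilon]])$. For $j \ge 3$, it follows that $\epsilon^2$ divides $\theta(\sigma_{ij})$ and $\epsilon$ divides $\theta(\nu_j)$. Hence $\theta(F_i') \equiv 0 \bmod \epsilon^3$, and $\epsilon^2$ divides the images of the three remaining coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\chi = 1$]
Let $\mathcal{R} = S[s_1,\ldots,s_{3n-3}] \subseteq S[1/\delta]$. Let $\mathfrak{n}$ be the ideal generated by the $s_l$ and the maximal ideal of $S$. The homomorphism $\theta$ shows that $\mathfrak{n}$ is proper, so it is maximal with residue field $k$. The ring $S$ is universally catenary and has the same fraction field as $\mathcal{R}$. By the dimension formula \cite[Theorem 15.6]{matsumura}, the ideal $\mathfrak{n}$ has height $3n-2$. Therefore $\mathcal{R}/(s_1,\ldots,s_{3n-3})$, which is a quotient of $S$, has dimension at least $1$. Normalizing a one-dimensional integral quotient of it, we obtain a local field $E$ and a homomorphism $\xi \colon \mathcal{R} \to \OO_E$ that kills each $s_l$. Its restriction to $S$ is local and has infinite image.

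Let $\Omega$ be an algebraically closed field containing $R$. Extend $\xi$ to a place $\V \to \bar{E}$, where $\V \supseteq \mathcal{R}$ is a valuation ring of $\Omega$. The algebra $\V + \V\LL$ is a finitely generated $\V$-module, so it preserves a free $\V$-lattice in $\Omega^2$. Any such lattice gives reductions $\bar{v}_i \in \sll(\bar{E})$. The components of the $\mu_l$ preserve the lattice, and the $s_l$ reduce to zero. Hence $f$ reduces to zero, and $x_i \mapsto 1+\bar{v}_i$ defines a representation $\rho \colon \pi \to \PGL_2(\bar{E})$.

As in Ribet's lemma \cite{ribet}, we may choose the lattice so that the $\bar{v}_i$ are not simultaneously diagonalizable. To see this, suppose that they are all diagonal in some basis. If some $\bar{v}_m$ is nonzero, its eigenvalues are distinct, and we choose the basis so that $v_m$ itself is diagonal. The generic matrices $v_i$ have no common eigenvector, so some upper right entry is nonzero. Let $\beta$ be one of least valuation. Conjugate by the diagonal matrix that divides the upper right entries by $\beta$ and multiplies the lower left entries by $\beta$. The new reductions are upper triangular, and one of them has upper right entry $1$. That one is either nilpotent or fails to commute with $\bar{v}_m$, as required.

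Suppose that $\rho$ is reducible. It is then upper triangular and nonsplit, so $H^1(M;\psi) \neq 0$, where $\psi$ is the ratio of its diagonal entries. The eigenvalues of $\bar{v}_i$ are the square roots of $\xi((v_i,v_i))$, so they have positive valuation. Thus $\psi$ reduces to $1$. If $E$ has characteristic $0$, this contradicts Hypothesis \ref{hyp}. If $E$ has characteristic $p$, then $\psi = 1$, since $\psi$ has finite order. The $\bar{v}_i$ are then strictly upper triangular, so $\xi$ kills all the invariants generating $S$, as well as $p$. This contradicts the infinitude of $\xi(S)$. Hence $\rho$ is irreducible.

Enlarge $E$ so that it contains the entries of the $\bar{v}_i$. The $\OO_E$-algebra that these matrices generate is a finite $\OO_E$-module, so it preserves a lattice. Modulo the maximal ideal of $\OO_E$, all the products $(\bar{v}_i,\bar{v}_j)$ vanish. The reductions of the $\bar{v}_i$ thus span an isotropic subspace of $\sll$, so they are multiples of a single nilpotent matrix. A conjugate of $\rho$ over a quadratic extension of $E$ is therefore a lift of $\bar{\rho}_1$.
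\end{proof}

\section{Pro-$p$ completions} \label{prop}

In this section, $p$ is odd.

\begin{lemma} \label{dense}
An irreducible lift of $\bar{\rho}_1$ has Zariski dense image in $\PGL_2$.
\end{lemma}

\begin{proof}
The closure $\Gamma$ of the image in $\PGL_2(\OO_E)$ is a pro-$p$ group. A proper algebraic subgroup of $\PGL_2$ is finite, fixes a point of ${\bf P}^1$, or preserves a pair of points. Since $\Gamma$ has no open subgroup of index $2$, it cannot preserve a pair without fixing both points. A finite $p$-subgroup of $\PGL_2$ is cyclic in characteristic $0$ and unipotent in characteristic $p$, so it also fixes a point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fmcor}]
Suppose that b fails. Then Hypothesis \ref{hyp} holds for $\chi = 1$. If $r \le 1$, then $P$ is procyclic with finite abelianization, which is a. If $r \ge 2$, then Theorem \ref{main} gives an irreducible lift. It extends continuously to $P$, and Lemma \ref{dense} gives c.

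In case b, the group $P$ has an open normal subgroup $P'$ with infinite abelianization. The quotient $P/[P',P']$ is then infinite, finitely generated, and virtually abelian, so it is $p$-adic analytic and linear over $\Q_p$. In case c with $M$ non-Haken, the lift constructed above has characteristic zero by Lemma \ref{charzero}. The image of $P$ is then a compact $p$-adic Lie group.
\end{proof}

The lift need not be faithful. It is faithful for the Galois rigid manifolds of \cite{bmrs}, whose Zariski dense representations in $\PGL_2(\C)$ are all Galois conjugates of the holonomy. For these we obtain a criterion for being residually a finite $p$-group.

\begin{corollary}
Let $M$ be a non-Haken hyperbolic manifold, all of whose Zariski dense representations in $\PGL_2(\C)$ are faithful. Suppose that its cyclic covers of $p$-power degree are rational homology spheres. Then $\pi$ is residually a finite $p$-group if and only if $H_1(M;\F_p)$ is not cyclic.
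\end{corollary}

\begin{proof}
If $H_1(M;\F_p)$ is cyclic, then $P$ is abelian, while $\pi$ is not. Otherwise, Theorem \ref{main} and Lemma \ref{dense} give a Zariski dense lift over a field of characteristic zero. Embedding this field in $\C$ shows that the lift is faithful. Its image lies in a pro-$p$ group.
\end{proof}

\begin{example}
Let $M$ be the Seifert manifold with fundamental group
$$
  \langle q_1, q_2, q_3, h \mid h \text{ central},\ q_i^3h = 1,\ q_1q_2q_3 = 1 \rangle,
$$
and let $p = 3$. The group $H_1(M;\Z)$ has order $27$, and $r = 2$ for $\chi = 1$. Since $\pi$ is a central extension of a Euclidean triangle group, it is solvable. By Lemma \ref{dense}, there is no irreducible lift of $\bar{\rho}_1$. Here a cyclic cover of degree $3$ is a circle bundle over a torus. So Hypothesis \ref{hyp} cannot be weakened to the finiteness of $H_1(M;\Z)$, and case b of Corollary \ref{fmcor} is needed.
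\end{example}

\end{document}
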